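\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}

\renewcommand{\Im}{\mathrm{Im}}
\newcommand{\md}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Zeros of Hecke cusp forms at the Planck scale]{The optimal rate of equidistribution for the zeros of almost all Hecke cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for almost all Hecke cusp forms of a given large weight $k$, the Wasserstein distance between the zeros and the uniform measure on the modular surface is $k^{-1/2+o(1)}$. This is the best possible rate in the equidistribution theorem of Rudnick and Holowinsky--Soundararajan. For almost all forms we also obtain the expected number of zeros in almost every disc of radius $k^{-1/2+\eps}$, just above the Planck scale, and in every disc of radius $k^{-1/6+\eps}$ within a fixed compact set. The main ingredient is a variance estimate for the mass of these forms in shrinking discs. All results are unconditional and involve no average over the weight.
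\end{abstract}

\maketitle

\section{Introduction}

A basic question about a modular form of large weight is how evenly its zeros are spread. The zeros of Hecke cusp forms are known to equidistribute, and the subject of this paper is the rate at which they do so, and the smallest scale on which this remains true. Work on the location of these zeros includes \cite{Rud05,HS10,GS12,LMR18}. Part of it concerns zeros lying on special geodesics, which we do not consider here.

Let $\Gamma=\mathrm{PSL}_2(\bb Z)$ and $X=\Gamma\backslash\bb H$. Write $\md A=y^{-2}\md x\md y$, so that $\mu=\frac3\pi A$ is a probability measure on $X$. For a large even integer $k$, let $H_k$ be the set of Hecke cusp forms
\[
f(z)=\sum_{n=1}^\infty\lambda_f(n)n^{(k-1)/2}e(nz),\qquad\lambda_f(1)=1,
\]
of weight $k$ for $\Gamma$. There are $k/12+O(1)$ of them, and $\bb E$ denotes the average over $f\in H_k$. Each $f$ has a simple zero at the cusp, so by the valence formula
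\[
\nu_f=\frac{12}{k-12}\sum_{\rho\in X}\frac{\ord_\rho f}{|\Gamma_\rho|}\,\delta_\rho
\]
is a probability measure. Here $\Gamma_\rho$ is the stabilizer of $\rho$.

Rudnick \cite{Rud05}, building on \cite{NV98,SZ99}, proved that equidistribution of the mass $y^k|f|^2$ implies $\nu_f\to\mu$ as $k\to\infty$. Holowinsky and Soundararajan \cite{HS10} then established the equidistribution of mass. There are two natural ways to quantify the conclusion. The first is the Wasserstein distance
\[
W_1(\nu_f,\mu)=\sup_\psi\left|\int_X\psi\md\nu_f-\int_X\psi\md\mu\right|,
\]
where $\psi$ runs over the $1$-Lipschitz functions for the hyperbolic metric (see \cite{Hum25} for its use in other arithmetic problems on $X$). The second is to compare the number $N_f(z,r)$ of zeros in the hyperbolic disc $B(z,r)\subset\bb H$ with its mean value $(k-12)\sinh^2(r/2)$. As there are about $k/12$ zeros, the limit in both cases is the Planck scale $k^{-1/2}$.

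The known results are far from this limit. Lester, Matom\"aki and Radziwi\l\l\ \cite{LMR18} proved an asymptotic formula for $N_f(z,r)$, with $z$ in a fixed compact set, when $r$ exceeds a small negative power of $\log k$. Using an estimate of Luo and Sarnak \cite{LS03}, they reached a small negative power of $k$ for almost all $f\in H_k$. Under the generalized Lindel\"of hypothesis they reached $r\geq k^{-1/8+\eps}$ for every $f$. Our aim is to reach the Planck scale unconditionally for almost all $f$.

With $\Delta$ the cusp form of weight $12$, put
\[
S_f(z)=\left|y\left(\frac{f'}{f}(z)-\frac{\Delta'}{\Delta}(z)\right)-\frac{i(k-12)}2\right|.
\]
This function is $\Gamma$-invariant, and by the argument principle its integral along a closed curve controls the error in the count of zeros inside.

\begin{theorem}\label{thm main}
For every $\eps>0$,
\[
\bb E\left[\int_XS_f\md\mu\right]\ll k^{1/2+\eps}.
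\]
\end{theorem}

\begin{corollary}\label{cor 1}
Every $f\in H_k$ satisfies $W_1(\nu_f,\mu)\gg k^{-1/2}$, and
\[
\bb E[W_1(\nu_f,\mu)]\ll k^{-1/2+\eps}.
\]
In particular, for fixed $0<\delta<1/2$, all but $O(k^{1-\delta+\eps})$ forms $f\in H_k$ satisfy
\begin{equation}\label{good f}
W_1(\nu_f,\mu)\leq k^{-1/2+\delta}.
\end{equation}
\end{corollary}

\begin{corollary}\label{cor 2}
Uniformly for $0<r\leq1$,
\begin{equation}\label{disc mean}
\bb E\left[\int_X\left|N_f(z,r)-(k-12)\sinh^2\frac r2\right|\md\mu(z)\right]\ll rk^{1/2+\eps}.
\end{equation}
Moreover, if $f$ satisfies \eqref{good f} and $\Omega\subset\bb H$ is compact, then for all $z\in\Omega$ and $k^{-1/6+\delta/3}\leq r\leq1$,
\begin{equation}\label{disc all}
N_f(z,r)=(k-12)\sinh^2\frac r2+O_\Omega\big(r^{1/2}k^{3/4+\delta/2}\big).
\end{equation}
\end{corollary}

Up to $k^\eps$, the bound in \eqref{disc mean} is the square root of the main term. It therefore gives an asymptotic formula for almost all $f$ and almost all $z$ as soon as $r\geq k^{-1/2+\eps}$. The estimate \eqref{disc all} gives one for almost all $f$ and all $z\in\Omega$ when $r\geq k^{-1/6+\eps}$. We do not prove a power saving for every individual $f$, nor do we reach the Planck scale for all centres at once.

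The arithmetic input for Theorem~\ref{thm main} concerns the mass of $f$. Let $F=c_fy^{k/2}|f|$, where $c_f>0$ is chosen so that $\int_XF^2\md\mu=1$, and let $\mc M_rg(z)$ be the average of a function $g$ over $B(z,r)$.

\begin{theorem}\label{thm variance}
Uniformly for $0<r\leq1$,
\[
\bb E\left[\int_X\big|\mc M_r(F^2)-1\big|^2\md\mu\right]\ll\frac{k^\eps}{1+r\sqrt k}.
\]
\end{theorem}

The mass of a Hecke eigenform is conjectured to equidistribute in almost every disc above the Planck scale (see \cite[\S1]{HK20}). For Maass forms this was proved by Humphries \cite{Hum18} under the generalized Lindel\"of hypothesis, and by Humphries and Khan \cite{HK20} in the dihedral case. Nordentoft, Petridis and Risager \cite{NPR20} treated almost all holomorphic forms on sets shrinking towards the cusp. Theorem~\ref{thm variance} proves the holomorphic version of the conjecture for almost all forms of each weight. For $r\leq k^{-1/2}$ it reduces to a fourth moment bound of the type obtained by Khayutin and Steiner \cite{KhSt20}.

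\subsection{Notations}
We write $z=x+iy$ and $e(x)=e^{2\pi ix}$, and $\mc F$ is the standard fundamental domain for $\Gamma$. Distances and gradients are hyperbolic. Norms and inner products of functions on $X$ are taken with respect to $\md A$. The number $\eps>0$ is arbitrarily small and may change from line to line, and implied constants may depend on it.

Let $\{u_j\}$ be an orthonormal basis of Hecke--Maass cusp forms on $X$, with eigenvalues $\frac14+\tau_j^2$, where $\tau_j>1$. Let $E_\tau=E(\cdot,\frac12+i\tau)$ be the Eisenstein series. For $T\geq1$, we denote by $\Pi_T$ the spectral projection on $L^2(X)$ given by
\begin{equation}\label{def Pi}
\|\Pi_Tg\|^2=\sum_{\tau_j\leq T}|\langle g,u_j\rangle|^2+\frac1{4\pi}\int_{-T}^T|\langle g,E_\tau\rangle|^2\md\tau.
\end{equation}
It annihilates constants. We use Deligne's bound for $\lambda_f(n)$ and the standard estimates (see \cite{HL94} and its appendix for the lower bound)
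\begin{equation}\label{norm}
\int_{\mc F}y^k|f|^2\md A=\frac{\Gamma(k)L(1,\mathrm{sym}^2f)}{2\pi^2(4\pi)^{k-1}},\qquad\frac1{\log k}\ll L(1,\mathrm{sym}^2f)\ll(\log k)^3.
\end{equation}

\section{Proofs of Corollaries~\ref{cor 1} and~\ref{cor 2}}

We begin by deducing the two corollaries from Theorem~\ref{thm main}. The function $\phi=\log(y^{(k-12)/2}|f/\Delta|)$ is $\Gamma$-invariant, and $|\nabla\phi|=S_f$. Its hyperbolic Laplacian, as a distribution on $\bb H$, is
\[
2\pi\sum_{\rho\in\bb H}(\ord_\rho f)\,\delta_\rho-\frac{k-12}2\md A.
\]
Thus, for a compactly supported Lipschitz function $\psi$ on $X$, integration by parts gives
\[
\int_X\psi\md\nu_f-\int_X\psi\md\mu=-\frac2{k-12}\int_X\nabla\psi\cdot\nabla\phi\md\mu.
\]
Truncating a real $1$-Lipschitz function at $\pm\max\{m-\dist(\cdot,i),0\}$ leaves it $1$-Lipschitz and makes its support compact. Letting $m\to\infty$ and using dominated convergence, we obtain
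\[
W_1(\nu_f,\mu)\leq\frac2{k-12}\int_XS_f\md\mu.
\]
The upper bounds in Corollary~\ref{cor 1} now follow from Theorem~\ref{thm main} and Markov's inequality. For the lower bound, let $\psi$ be the distance to the support of $\nu_f$, which has at most $k$ points. Then $\int\psi\md\nu_f=0$ and $\mu\{\psi\leq\eta\}\ll k\eta^2$ for $\eta\le1$, so that $\int\psi\md\mu\gg k^{-1/2}$.

Next, if no zero lies on $\partial B(z,r)$, then Green's theorem gives
\[
\left|N_f(z,r)-(k-12)\sinh^2\frac r2\right|\leq\frac1{2\pi}\int_{\partial B(z,r)}S_f\md s.
\]
The circle has length $2\pi\sinh r$, and averaging over circles preserves integrals over $X$. Hence the right-hand side has integral $\sinh r\int_XS_f\md\mu$ with respect to $\mu$. This proves \eqref{disc mean}.

Finally, let $z\in\Omega$ and $0<\eta\leq r$. Choose $\eta^{-1}$-Lipschitz functions $\psi^\pm$ on $\bb H$ with
\[
\mathbf 1_{B(z,r-\eta)}\leq\psi^-\leq\mathbf 1_{B(z,r)}\leq\psi^+\leq\mathbf 1_{B(z,r+\eta)}.
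\]
The sums $\sum_{\gamma\in\Gamma}\psi^\pm\circ\gamma$ have Lipschitz constant $O_\Omega(\eta^{-1})$. Using them as test functions, we find
\[
N_f(z,r)-(k-12)\sinh^2\frac r2\ll_\Omega kr\eta+\frac k\eta W_1(\nu_f,\mu).
\]
The choice $\eta=(k^{-1/2+\delta}/r)^{1/2}$ is admissible in the stated range of $r$, and it gives \eqref{disc all}.

\section{Proof of the variance estimate, Theorem~\ref{thm variance}}

The plan of this section is as follows. The sum $\sum_f\lambda_f(n)F^2$ is a sum over integer matrices of determinant $n$, and those of trace $t$ are concentrated near the Heegner points of discriminant $t^2-4n$. Two distinct discriminants occur together for only $O(k^\eps)$ values of $n$. It is then enough to know that the Heegner points of two discriminants are uncorrelated in mean square, and we deduce this from a large sieve inequality in weight $1/2$.

\subsection{A large sieve inequality in weight $1/2$}

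A Maass cusp form $g$ of weight $1/2$ for $\Gamma_0(4)$ with eigenvalue $\frac14+\frac14\tau^2$ has an expansion
\[
g(z)=\sum_{n\neq0}b_g(n)W_{\sgn(n)/4,\,i\tau/2}(4\pi|n|y)e(nx).
\]
Inequalities of the following type go back to Deshouillers and Iwaniec \cite{DI82}, and half-integral weight was treated by Lam \cite{Lam14}. We include a proof of the version that we need. The test vectors in it are modelled on the analytic newvectors of Jana and Nelson \cite{JN19}.

\begin{lemma}[cf. \cite{DI82,Lam14}]\label{lem large sieve}
Let $T,Y\geq1$. Let $\mc G$ be a finite orthonormal set of such forms, with parameters $1\leq\tau_g\leq T$. Then for any complex numbers $\alpha_g$,
\[
\sum_{Y<D\leq2Y}D\bigg|\sum_{g\in\mc G}\alpha_gb_g(-D)\bigg|^2\ll(Y+T^2)\sum_{g\in\mc G}|\alpha_g|^2\tau_g^{1/2}e^{\pi\tau_g/2}.
\]
\end{lemma}

\begin{proof}
We work on the double cover of $\mathrm{SL}_2(\bb R)$, with the lifts of the one-parameter subgroups
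\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad\bar n(v)=\begin{pmatrix}1&0\\v&1\end{pmatrix}.
\]
Let $\mathsf E,\mathsf H,\mathsf L$ be the right derivatives at $s=0$ along $n(s),a(e^s),\bar n(s)$. The Casimir operator is $\mathsf H^2-\mathsf H+\mathsf{EL}$. On the points $n(x)a(y)$ we have $\mathsf E=y\partial_x$ and $\mathsf H=y\partial_y$.

Each $g$ lifts to a cusp form $\Phi_g$ on the group, of norm $1$, with $\Phi_g(n(x)a(y))=g(x+iy)$. Under right translation the $\Phi_g$ generate mutually orthogonal cuspidal representations $\pi_g$, and the Casimir operator acts on $\pi_g$ by $-\frac14(1+\tau_g^2)$. If $V$ lies in the sum of these representations, then $|V|$ is a function on $\Gamma_0(4)\backslash\mathrm{PSL}_2(\bb R)$.

Fix a non-zero smooth function $\omega$ supported in $[1,2]$, and put $W_g(y)=W_{-1/4,i\tau_g/2}(4\pi y)$. This function is real and has no large zeros, so there is an $R>0$, depending on $g$, with $W_g(Ry)\neq0$ for $1\le y\le2$. Let $\vartheta$ be the Schwartz function for which $\int\vartheta(x)e(-x\xi)\md x$ equals $\omega(\xi)/W_g(R\xi)$ on $[1,2]$ and vanishes elsewhere. Define
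\[
V_g(h)=\int_{\bb R}\vartheta(x)\Phi_g(hn(x)a(R))\md x.
\]
Both $V_g$ and $\mathsf LV_g$ are smooth vectors of $\pi_g$. They are bounded, since $\Phi_g$ and its derivatives are. The Fourier expansion of $g$ gives
\begin{equation}\label{V expansion}
V_g(n(x)a(y))=\sum_{D\geq1}b_g(-D)\omega(Dy)e(-Dx).
\end{equation}
On the points $n(x)a(y)$ the Casimir equation reads $y\partial_x\mathsf LV_g=-\frac14(1+\tau_g^2)V_g-y^2\partial_y^2V_g$. As $\mathsf LV_g$ is cuspidal, it follows that $\mathsf LV_g$ has the expansion \eqref{V expansion} with $\omega$ replaced by
\[
\omega_g(y)=\frac{\frac14(1+\tau_g^2)\omega(y)+y^2\omega''(y)}{2\pi iy}\ll T^2.
\]

We now estimate the norms of these vectors. For bounded continuous $V$, the function $m_V(y)=\int_0^1|V(n(x)a(y))|^2\md x$ is bounded. By the equidistribution of long closed horocycles \cite{Sar81}, it tends to $c\|V\|^2$ as $y\to0$, where $c>0$ is absolute. Parseval's identity, and the substitution $s\mapsto Dy/s$ in each term, show that
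\[
\int_0^\infty m_{V_g}(y/s)W_g(s)^2\frac{\md s}s\leq\int_0^\infty m_{\Phi_g}(y/s)|\omega(s)|^2\frac{\md s}s.
\]
Letting $y\to0$ gives $\|V_g\|^2\ll I_g^{-1}$, where, by \cite[7.611.4]{GR} and Stirling's formula,
\[
I_g=\int_0^\infty W_g(s)^2\frac{\md s}s=\frac{2\pi\,\Im\frac{\Gamma'}\Gamma(\frac34+\frac{i\tau_g}2)}{\sinh(\pi\tau_g)|\Gamma(\frac34+\frac{i\tau_g}2)|^2}\asymp\tau_g^{-1/2}e^{-\pi\tau_g/2}.
\]
The same argument with $\omega_g$ gives $\|\mathsf LV_g\|^2\ll T^4I_g^{-1}$. By orthogonality, $V=\sum_g\alpha_gV_g$ therefore satisfies
\begin{equation}\label{V norm}
\|V\|^2+T^{-4}\|\mathsf LV\|^2\ll\sum_{g}|\alpha_g|^2\tau_g^{1/2}e^{\pi\tau_g/2}.
\end{equation}

By \eqref{V expansion}, followed by the one-variable Sobolev inequality in $v$, the left-hand side in the lemma is
\begin{align*}
&\ll\int_{1/(2Y)}^{2/Y}\int_0^1|V(n(x)a(y))|^2\frac{\md x\md y}{y^2}\\
&\ll T^2\int_0^{T^{-2}}\int_{1/(2Y)}^{2/Y}\int_0^1\big(|V|^2+T^{-4}|\mathsf LV|^2\big)(n(x)a(y)\bar n(v))\frac{\md x\md y\md v}{y^2}.
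\end{align*}
The last measure is a Haar measure. In view of \eqref{V norm}, it remains to show that the region of integration, with $0\le x<1$, covers each point $h$ of the quotient at most $1+2Y/T^2$ times.

The bottom row of $n(x)a(y)\bar n(v)$ is $y^{-1/2}(v,1)$. It lies in a fixed triangle of area $Y/T^2$ with a vertex at the origin. A translate $\gamma h$ in the region is determined by its bottom row, which is a primitive vector of the unimodular lattice $\bb Z^2h$. Order these vectors by argument. Consecutive ones span non-overlapping triangles of area at least $1/2$, so there are at most $1+2Y/T^2$ of them.
\end{proof}

\subsection{Sums over Heegner points}

For an integral binary quadratic form $Q=[q_1,q_2,q_3]$, not necessarily primitive, write $D(Q)=4q_1q_3-q_2^2$. If $Q$ is definite, let $z_Q\in\bb H$ be the root of $Q(z,1)$. For $D\geq1$ and a function $u$ on $X$, put
\[
\Tr_D(u)=\sum_Q\frac{u(z_Q)}{|\Gamma_{z_Q}|},
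\]
where $Q$ runs over the classes of positive definite forms with $D(Q)=D$. Set
\[
G_T(D_1,D_2)=\sum_{\tau_j\leq T}\Tr_{D_1}(u_j)\ov{\Tr_{D_2}(u_j)}+\frac1{4\pi}\int_{-T}^T\Tr_{D_1}(E_\tau)\ov{\Tr_{D_2}(E_\tau)}\md\tau.
\]
Blomer and Corbett \cite{BC22} proved a trace formula for smoothed sums of this kind. We need a mean square estimate.

\begin{lemma}\label{lem Heegner}
For $T\geq1$ and $Y\geq T^2$,
\[
\sum_{Y<D_1,D_2\leq2Y}|G_T(D_1,D_2)|^2\ll Y^{3+\eps}T^2.
\]
\end{lemma}

\begin{proof}
We show that the cuspidal and continuous parts of the matrix $G_T$ both have Hilbert--Schmidt norm $O(Y^{3/2+\eps}T)$.

The traces of an odd cusp form vanish. Let
\[
\varphi(z)=2\sqrt y\sum_{n\neq0}\lambda_\varphi(|n|)K_{i\tau}(2\pi|n|y)e(nx),\qquad\lambda_\varphi(1)=1,
\]
be an even Hecke--Maass cusp form. The theorem of Katok and Sarnak \cite{KS93} states that, with absolute constants $c_1,c_2>0$,
\[
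\frac{\Tr_D(\varphi)}{\|\varphi\|^2}=c_1D^{3/4}\sum_{g\in\mc B(\varphi)}b_g(-D)\ov{b_g(1)},\qquad\frac1{\|\varphi\|^2}\int_0^\infty\varphi(iy)\frac{\md y}y=c_2\sum_{g\in\mc B(\varphi)}|b_g(1)|^2.
\]
Here $\mc B(\varphi)$ consists of those members of a fixed orthonormal basis of cusp forms in Kohnen's plus space whose Shimura lift is $\varphi$. They have eigenvalue $\frac14+\frac14\tau^2$, and the sets $\mc B(\varphi)$ are disjoint. Also
\[
\int_0^\infty\varphi(iy)\frac{\md y}y=\pi^{-1/2}\left|\Gamma\left(\tfrac14+\tfrac{i\tau}2\right)\right|^2L(\tfrac12,\varphi)\asymp\tau^{-1/2}e^{-\pi\tau/2}L(\tfrac12,\varphi).
\]
Suppose that the traces of $u_j=\varphi/\|\varphi\|$ do not all vanish, and let $g_j$ be $\sum_{g\in\mc B(\varphi)}\ov{b_g(1)}g$ divided by its norm. The forms $g_j$ are orthonormal, and the formulas above give
\[
\Tr_D(u_j)=\ell_j^{1/2}M_{D,j},\qquad M_{D,j}=\tau_j^{-1/4}e^{-\pi\tau_j/4}D^{3/4}b_{g_j}(-D),\qquad0\leq\ell_j\ll L(\tfrac12,u_j).
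\]
By Lemma~\ref{lem large sieve}, the matrix $M$ indexed by $Y<D\leq2Y$ and $\tau_j\leq T$ has operator norm $\|M\|\ll Y^{3/4}$. The cuspidal part of $G_T$ is $M\,\mathrm{diag}(\ell_j)M^*$, so its Hilbert--Schmidt norm is at most
\[
\|M\|^2\bigg(\sum_{\tau_j\leq T}\ell_j^2\bigg)^{1/2}\ll Y^{3/2}T^{1+\eps}.
\]
Here we used the standard bound $\sum_{\tau_j\leq T}L(\frac12,u_j)^2\ll T^{2+\eps}$ (see \cite{Mot92}).

The continuous part is positive semidefinite, so it suffices to bound its trace. Write $-D=dm^2$ with $d$ a fundamental discriminant. By \cite[\S2]{Zag77},
\[
\Tr_D(E(\cdot,s))=\left(\frac{\sqrt D}2\right)^s\frac{\zeta(s)L(s,\chi_d)}{\zeta(2s)}\sum_{l\mid m}\frac{\mu(l)\chi_d(l)}{l^s}\sigma_{1-2s}\left(\frac ml\right),
\]
where $\mu(l)$ is the M\"obius function. Consequently, for $Y<D\le2Y$ and $|\tau|\leq T$,
\[
|\Tr_D(E_\tau)|^2\ll Y^{1/2+\eps}|\zeta(\tfrac12+i\tau)L(\tfrac12+i\tau,\chi_d)|^2.
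\]
It is shown in \cite[\S1.4]{BC22} that, for any function $\alpha$ and any $Z\geq1$,
\[
\int_{-T}^T\alpha(\tau)\sum_{|d|\leq Z}|L(\tfrac12+i\tau,\chi_d)|^2\md\tau\ll\left(\int_{-T}^T|\alpha(\tau)|^2\md\tau\right)^{1/2}(T^{1/2}Z)^{1+\eps}.
\]
Take $\alpha(\tau)=|\zeta(\frac12+i\tau)|^2$ and $Z=2Y/m^2$, apply the fourth moment bound for $\zeta$, and sum over $m$. The trace is then $O(Y^{3/2+\eps}T)$, as required.
\end{proof}

\subsection{The kernel of the Hecke operators}

As in \cite{KhSt20}, we reduce the average over $H_k$ to a mean square of Hecke translates of the Bergman kernel.

\begin{lemma}\label{lem dual}
For any elements $a_f$ of a Hilbert space,
\[
\sum_{f\in H_k}\|a_f\|^2\ll\frac{\log k}k\sum_{n\leq k}\bigg\|\sum_{f\in H_k}\lambda_f(n)a_f\bigg\|^2.
\]
\end{lemma}

\begin{proof}
We may assume that the $a_f$ are scalars. Integrate $y^k|\sum_fa_ff|^2$ over $\mc F$, and enlarge $\mc F$ to the strip $|x|\leq1/2$, $y\geq\sqrt3/2$. Orthogonality, Parseval's identity and \eqref{norm} give
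\[
\sum_f|a_f|^2\ll\frac{\log k}k\sum_{n\geq1}\bigg|\sum_f\lambda_f(n)a_f\bigg|^2\frac{\Gamma(k-1,2\sqrt3\pi n)}{\Gamma(k-1)},
\]
where $\Gamma(\cdot,\cdot)$ is the incomplete Gamma function. The last ratio is at most $\min\{1,2^{k}e^{-\sqrt3\pi n}\}$, which is at most $e^{-4n}$ for $n>k$. By Cauchy--Schwarz and Deligne's bound, the terms with $n>k$ contribute $O(e^{-k}\sum_f|a_f|^2)$, and this is absorbed by the left-hand side.
\end{proof}

For a form $Q$ and $z\in\bb H$, put
\[
Q_z=\frac{q_1|z|^2+q_2x+q_3}y,\qquad R_Q(z)=\frac{|Q(z,1)|}y.
\]
Direct calculation shows that
\begin{equation}\label{Q identities}
R_Q(z)^2=Q_z^2-D(Q)=(Q_z-2q_1y)^2+(2q_1x+q_2)^2.
\end{equation}
If $Q$ is positive definite and $D=D(Q)$, then
\begin{equation}\label{Q distance}
Q_z=\sqrt D\cosh\dist(z,z_Q),\qquad R_Q(z)=\sqrt D\sinh\dist(z,z_Q).
\end{equation}
Petersson's formula for the kernel of the $n$th Hecke operator (see \cite[\S2]{Zag77}) reads
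\begin{equation}\label{kernel}
\sum_{f\in H_k}\lambda_f(n)F(z)^2=\frac{k-1}{24\sqrt n}K_n(z),\qquad K_n(z)=\sum_{ad-bc=n}\left(\frac{2iy\sqrt n}{az+b-\bar z(cz+d)}\right)^k.
\end{equation}
Setting $t=a+d$ and $Q=[c,d-a,-b]$, we obtain
\begin{equation}\label{kernel Q}
K_n(z)=\sum_{t\in\bb Z}\ \sum_{D(Q)=4n-t^2}\left(\frac{t+iQ_z}{2\sqrt n}\right)^{-k}.
\end{equation}
By \eqref{Q identities}, the summand has absolute value $(1+R_Q(z)^2/4n)^{-k/2}$.

Fix $T\geq1$ and put $U=\min\{T,2\sqrt k\}$. For $n\le k$ and $z\in\mc F$, split \eqref{kernel Q} as $K_n=K_n^{(1)}+K_n^{(2)}+K_n^{(3)}$ according to the conditions
\[
(1)\quad q_1=0,\qquad\quad(2)\quad q_1\neq0,\ D(Q)\leq U^2,\qquad\quad(3)\quad D(Q)>U^2.
\]
We identify $X$ with $\mc F$ and treat the three parts in turn.

\begin{lemma}\label{lem K1}
We have $\displaystyle\sum_{n\leq k}\frac kn\|\Pi_TK_n^{(1)}\|^2\ll k^{1/2+\eps}$.
\end{lemma}

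\begin{proof}
By the Lipschitz summation formula, for $\xi>0$,
\[
\beta(\xi):=\frac{\xi^k}{\Gamma(k)}\sum_{m\geq1}m^{k-1}e^{-m\xi}=\sum_{b\in\bb Z}\left(1+\frac{2\pi ib}\xi\right)^{-k}.
\]
The second expression gives
\[
|\beta(\xi)-1|\leq2\sum_{b\geq1}\left(1+\frac{2\pi^2kb^2}{\xi^2}\right)^{-1}\ll\frac\xi{\sqrt k}.
\]
The first, together with $\Gamma(k,x)\leq\Gamma(k)\min\{1,k/x\}$, gives
\[
\int_{\sqrt k}^\infty\beta(\xi)\frac{\md\xi}\xi\leq\sum_{m\geq1}\frac1m\min\left\{1,\frac{\sqrt k}m\right\}\ll\log k.
\]
Splitting the range at $\sqrt k$, we deduce that
\begin{equation}\label{beta}
\int_0^\infty|\beta(\xi)-1|^2\frac{\md\xi}{\xi^2}\ll\frac{\log k}{\sqrt k}.
\end{equation}

Now $K_n^{(1)}$ is twice the contribution to \eqref{kernel} of the matrices with $c=0$ and $a,d>0$. When $a=d$, the sum over $b$ equals $\beta(4\pi ay)$. We may subtract $1$ from it, since $\Pi_T$ annihilates constants. By \eqref{beta}, these terms contribute
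\[
\ll\sum_{a\leq\sqrt k}\frac k{a^2}\cdot\frac{a\log k}{\sqrt k}\ll k^{1/2+\eps}.
\]
When $a\neq d$, the Lipschitz formula bounds the sum over $b$ in absolute value by
\[
\left(1+\frac{(a-d)^2}{4n}\right)^{-k/2}\beta(2\pi(a+d)y).
\]
By \eqref{beta}, the second factor has squared norm $O(1+(a+d)k^{-1/2}\log k)$. The first factor is $O(k^{-100})$ unless $(a-d)^2\leq(n/k)\log^2k$. In that case $k/n\leq\log^2k$, $|a-d|\leq\log k$ and $a+d\ll\sqrt k$. There are $O(\sqrt k\log k)$ such pairs $(a,d)$ in all, and $O(\log k)$ for each $n$. They too contribute $O(k^{1/2+\eps})$.
\end{proof}

\begin{lemma}\label{lem K2}
We have $\displaystyle\sum_{n\leq k}\frac kn\|K_n^{(2)}\|^2\ll k^{1/2+\eps}U$.
\end{lemma}

\begin{proof}
For $z\in\mc F$ and $Z>0$, let $\mc Q(z,Z)$ be the set of forms with $q_1\neq0$, $D(Q)\leq U^2$ and $R_Q(z)\leq Z$. We claim that
\begin{align}
\#\mc Q(z,Z)&\ll U(1+Z)^3,\label{count a}\\
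\#\{Q\in\mc Q(z,Z):D(Q)=D\}&\ll(1+Z)^2\quad\text{for each }D,\label{count b}\\
\int_{\mc F}\#\mc Q(z,Z)\md A&\ll UZ^2(1+Z).\label{count c}
\end{align}
By \eqref{Q identities}, every $Q\in\mc Q(z,Z)$ satisfies
\[
|Q_z|\leq U+Z,\qquad|Q_z-2q_1y|\leq Z,\qquad|2q_1x+q_2|\leq Z.
\]
There are thus at most $(U+2Z)/y$ choices for $q_1\neq0$, then at most $1+2Z$ for $q_2$, and then at most $1+2Zy$ for $q_3$. Since $y\geq\sqrt3/2$, this gives \eqref{count a}.

If $D$ is given, then $|Q_z|=(D+R_Q(z)^2)^{1/2}$ is confined to an interval of length $Z$. This leaves $O(1+Z)$ choices for each of $q_1$ and $q_2$, and these determine $q_3$. Hence \eqref{count b} holds.

For $Z>1/2$, \eqref{count c} follows from \eqref{count a}. For $Z\leq1/2$ only definite forms occur, because $D(Q)\leq0$ would give $|Q_z|\leq Z$ and so $|q_1|y\leq Z$. Unfolding and using \eqref{Q distance}, we bound the integral in \eqref{count c} by
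\[
\ll Z^2\sum_{1\le D\leq U^2}\frac{\Tr_D(1)}D\ll Z^2U,
\]
where we used the classical estimate $\sum_{D\leq x}\Tr_D(1)\ll x^{3/2}$ for the Hurwitz class numbers.

Now restrict to a dyadic range $N<n\leq2N$, with $n\leq k$, and take $Z=(2N/k)^{1/2}\log k$. If $R_Q(z)>Z$, then
\[
\left(1+\frac{R_Q(z)^2}{4n}\right)^{-k/2}\leq\left(1+\frac{\log^2k}{4k}\right)^{-k/4}\left(1+\frac{R_Q(z)^2}{4k}\right)^{-k/4}\ll\frac{k^{-100}}{(1+R_Q(z))^4}.
\]
As $n$ and $Q$ determine $t$ up to sign, \eqref{count a} shows that
\[
|K_n^{(2)}(z)|\leq P_n(z)+O(k^{-99}),\qquad P_n(z)=\#\{(t,Q):Q\in\mc Q(z,Z),\ t^2+D(Q)=4n\}.
\]
The sum $\sum_nP_n(z)^2$ counts solutions of $t_1^2+D(Q_1)=t_2^2+D(Q_2)$ with $Q_i\in\mc Q(z,Z)$. Here $-Z^2\leq D(Q_i)\leq4k$, and so $t_i\ll\sqrt k$.

Fix $Q_1$. By \eqref{count b}, there are $O(k^{1/2+\eps})$ solutions with $D(Q_2)=D(Q_1)$. Otherwise there are $O(Uk^\eps)$ choices of $Q_2$ by \eqref{count a}, and then $O(k^\eps)$ choices of $(t_1,t_2)$ by the divisor bound. Since $U\le2\sqrt k$, it follows from \eqref{count c} that
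\[
\sum_n\|P_n\|^2\ll k^{1/2+\eps}\int_{\mc F}\#\mc Q(z,Z)\md A\ll k^{1/2+\eps}U\frac Nk.
\]
Multiplying by $k/N$ and summing over the dyadic ranges proves the lemma.
\end{proof}

\begin{lemma}\label{lem K3}
We have $\displaystyle\sum_{n\leq k}\frac kn\|\Pi_TK_n^{(3)}\|^2\ll k^{1/2+\eps}U$.
\end{lemma}

\begin{proof}
Write $D=4n-t^2$. Since $D\leq4k$, the sum $K_n^{(3)}$ is empty if $T\geq2\sqrt k$. We may therefore assume that $U=T$. Divide the pairs $(n,t)$ into $O(\log^2k)$ blocks
\[
N<n\leq\min\{2N,k\},\qquad Y<D\leq2Y,\qquad\text{where }T^2\leq Y\leq4k,
\]
and let $K_{n,Y}$ be the part of $K_n^{(3)}$ belonging to one block.

As $k$ is even, $(t,Q)$ and $(-t,-Q)$ contribute equally to \eqref{kernel Q}. Thus, by \eqref{Q distance},
\[
K_{n,Y}(z)=2\sum_t\sum_{\substack{D(Q)=D\\q_1>0}}\kappa_{n,t}(\cosh\dist(z,z_Q)),\qquad\kappa_{n,t}(w)=\left(\frac{t+iw\sqrt D}{2\sqrt n}\right)^{-k}.
\]
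For $w\geq1$ we have
\[
|\kappa_{n,t}(w)|=\left(1+\frac D{4n}(w^2-1)\right)^{-k/2}\leq\kappa(w):=\left(1+\frac Y{4N}(w-1)\right)^{-k/2},
\]
and $\int_1^\infty\kappa(w)\md w\ll N/(kY)$. Let $u$ be a cusp form or Eisenstein series with spectral parameter $\tau\in\bb R$. Unfolding and the mean value property of eigenfunctions \cite[Chapter 1]{Iwa02} give
\[
\langle K_{n,Y},u\rangle=4\pi\int_1^\infty P_{-1/2+i\tau}(w)\sum_t\kappa_{n,t}(w)\ov{\Tr_D(u)}\md w.
\]
The Legendre function here does not depend on $n$ or $t$, and it satisfies $|P_{-1/2+i\tau}(w)|\leq1$. We insert this formula into \eqref{def Pi}, apply Minkowski's inequality to the integral over $w$, discard the Legendre function, and expand the square of the sum over $t$. The result is
\[
\sum_n\|\Pi_TK_{n,Y}\|^2\ll\left(\frac N{kY}\right)^2\sum_{Y<D_1,D_2\leq2Y}m(D_1,D_2)|G_T(D_1,D_2)|,
\]
where $m(D_1,D_2)$ is the number of pairs with $|t_1|,|t_2|\leq2\sqrt k$ and $t_1^2+D_1=t_2^2+D_2$.

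We have $m(D_1,D_2)\ll\sqrt k$ when $D_1=D_2$, and $m(D_1,D_2)\ll k^\eps$ otherwise. Hence $\sum m(D_1,D_2)^2\ll k^{1+\eps}Y$. By Cauchy--Schwarz and Lemma~\ref{lem Heegner},
\[
\frac kN\sum_n\|\Pi_TK_{n,Y}\|^2\ll k^\eps\,\frac N{kY^2}\cdot(kY)^{1/2}\cdot Y^{3/2}T\ll k^{1/2+\eps}T.
\]
Summing over the blocks completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm variance}}

Apply Lemma~\ref{lem dual} with $a_f=\Pi_T(F^2)$. By \eqref{kernel} and Lemmas~\ref{lem K1}--\ref{lem K3}, for every $T\geq1$,
\begin{equation}\label{spectral variance}
\sum_{f\in H_k}\|\Pi_T(F^2)\|^2\ll\log k\sum_{n\leq k}\frac kn\|\Pi_TK_n\|^2\ll k^{1/2+\eps}\min\{T,\sqrt k\}.
\end{equation}
The operator $\mc M_r$ multiplies an eigenfunction with parameter $\tau$ by the Selberg transform \cite[Chapter 1]{Iwa02}
\[
\frac{2\sqrt2}{4\pi\sinh^2(r/2)}\int_{-r}^r(\cosh r-\cosh v)^{1/2}e^{i\tau v}\md v\ll\min\left\{1,\frac1{r|\tau|}\right\}.
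\]
The bound holds because $(\cosh r-\cosh v)^{1/2}$ vanishes at $v=\pm r$ and has total variation $O(r)$. Since $F^2-1$ is orthogonal to the constants, Parseval's identity gives
\[
\|\mc M_r(F^2)-1\|^2\ll\sum_{l\geq0}4^{-l}\|\Pi_{2^l/r}(F^2)\|^2.
\]
By \eqref{spectral variance}, the average of the right-hand side over $H_k$ is $O(k^{-1/2+\eps}\min\{1/r,\sqrt k\})$. This proves the theorem.

\section{Bounding $S_f$ for an individual form}

In this section we bound the integral of $S_f$ in terms of
\[
r_f(z)=\dist\big(z,\{z'\in\bb H:F(z')\geq\tfrac12\}\big).
\]
This function is finite, $\Gamma$-invariant and $1$-Lipschitz. Local lower bounds for $F$ were used to control the zeros in \cite[Theorem 2.1]{LMR18}. Here we let the scale of the argument depend on both $f$ and $z$, and we average over that scale only at the end. This device is due to Selberg \cite{Sel46}, who used it for the argument of Dirichlet $L$-functions (see \cite[\S\S4--5]{HZ25} for an explicit version).

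By Xia's bound $\sup F\ll k^{1/4+\eps}$ \cite{Xia07}, we may assume that $F\leq k$ everywhere.

\begin{lemma}\label{lem local}
Let $0<r\leq1$ and $\Lambda\geq0$, and suppose that $F(z_0)\geq e^{-\Lambda}$. Then
\[
\int_{B(z_0,2r)}|\nabla\log F|\md A\ll r(\Lambda+\log k+kr^2).
\]
\end{lemma}

\begin{proof}
In the coordinate $w=(z-z_0)/(z-\bar z_0)$ we have $F=|g(w)|(1-|w|^2)^{k/2}$, where $g$ is holomorphic in the unit disc. Put $s=\tanh3r\asymp r$. The disc $B(z_0,2r)$ becomes $|w|<\tanh r$, which is contained in $|w|\leq4s/5$. On $|w|\leq s$ the hyperbolic and Euclidean metrics are comparable, and
\[
\log\left|\frac{g(w)}{g(0)}\right|\leq\Lambda+\log k+k\log\cosh3r\ll\Lambda',\qquad\Lambda':=\Lambda+\log k+kr^2.
\]
By the lemmas of Jensen and Landau \cite[Lemmas 6.1 and 6.3]{MV}, $g$ has $O(\Lambda')$ zeros $w_l$ in $|w|\leq9s/10$, and
\[
\frac{g'}g(w)=\sum_l\frac1{w-w_l}+O\left(\frac{\Lambda'}r\right),\qquad|w|\leq\frac{4s}5.
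\]
The integral of $|g'/g|$ over $|w|\leq4s/5$ is therefore $O(r\Lambda')$. The gradient of $\frac k2\log(1-|w|^2)$ is $O(kr)$ on this disc, and it contributes $O(kr^3)$.
\end{proof}

\begin{proposition}\label{prop individual}
For every $f\in H_k$,
\[
\int_XS_f\md\mu\ll\left(k^{1/2}+k\int_0^1\mu\{r_f>r\}\md r\right)\log k.
\]
\end{proposition}

\begin{proof}
For $y\geq k$ and $n\geq2$, Deligne's bound gives $|\lambda_f(n)|n^{(k+1)/2}\leq n^k\leq e^{(n-1)y}$. Hence $f'/f=2\pi i+O(e^{-y})$ in this region, and the same is true of $\Delta'/\Delta$. So $S_f\ll k$ there, and the region contributes $O(1)$ to the integral.

Let $X_k$ be the part of $\mc F$ with $y\leq k$. Since $|\nabla\log(y^6|\Delta|)|\ll y$ on $\mc F$, we have
\[
\int_XS_f\md\mu\leq\int_{X_k}|\nabla\log F|\md\mu+O(\log k).
\]
For $\mc E\subset X$, let $\mc E^\eta$ be its $\eta$-neighbourhood. The operator $\mc M_\eta$ is self-adjoint, and $\mc M_\eta\mathbf 1_{\mc E^\eta}=1$ on $\mc E$. Therefore
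\begin{equation}\label{averaging}
\int_{\mc E}|\nabla\log F|\md\mu\leq\int_{\mc E^\eta}\mc M_\eta|\nabla\log F|\md\mu.
\end{equation}
Let $r_0$ be the power of $2$ with $k^{-1/2}<r_0\leq2k^{-1/2}$. We cover $X_k$ by the sets
\[
\{r_f\leq r_0\},\qquad\{r/2<r_f\leq r\}\quad(r=2r_0,4r_0,\ldots,1),\qquad X_k\cap\{r_f>1\}.
\]

Suppose that $r_0\le r\le1$ and that $z$ is within $r/4$ of a point where $r_f\leq r$. Then $B(z,r/4)\subset B(z_0,2r)$ for some $z_0$ with $F(z_0)\geq1/2$, and Lemma~\ref{lem local} gives
\[
\mc M_{r/4}|\nabla\log F|(z)\ll\frac{\log k+kr^2}r\ll kr\log k.
\]
By \eqref{averaging}, the first set contributes $O(k^{1/2}\log k)$, and the set $\{r/2<r_f\leq r\}$ contributes
\begin{equation}\label{dyadic}
\ll kr\,\mu\{r_f>r/4\}\log k.
\end{equation}

For the last set we take $\eta=1/4$. A point in its $\eta$-neighbourhood has $r_f>1/4$, and it has a representative $z\in\mc F$ with $y\leq2k$. Considering the first Fourier coefficient and using \eqref{norm}, we find
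\[
\int_{x-1/2}^{x+1/2}F(x'+iy)\md x'\geq c_fy^{k/2}e^{-2\pi y}\geq e^{-O(k\log k)}.
\]
So $F(z_0)\geq e^{-O(k\log k)}$ for some $z_0$ within distance $1$ of $z$. Lemma~\ref{lem local} with $r=1$ now gives $\mc M_{1/4}|\nabla\log F|(z)\ll k\log k$. The contribution of the last set is thus also bounded by \eqref{dyadic}, with $r=1$.

Finally, $r\,\mu\{r_f>r/4\}\leq8\int_{r/8}^{r/4}\mu\{r_f>s\}\md s$. Summing over the dyadic values of $r$ proves the proposition.
\end{proof}

\section{Proof of Theorem~\ref{thm main}}

If $r_f(z)>r$, then $F<1/2$ throughout $B(z,r)$, and so $|\mc M_r(F^2)(z)-1|\geq3/4$. Chebyshev's inequality and Theorem~\ref{thm variance} therefore give
\[
\bb E\big[\mu\{r_f>r\}\big]\ll\frac{k^\eps}{1+r\sqrt k},\qquad0<r\leq1.
\]
Averaging Proposition~\ref{prop individual} over $f\in H_k$, we conclude that
\[
\bb E\left[\int_XS_f\md\mu\right]\ll k^{1/2}\log k+k^{1+\eps}\int_0^1\frac{\md r}{1+r\sqrt k}\ll k^{1/2+\eps}.
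\]
This completes the proof.

\end{document}
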